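\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\renewcommand{\SS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}

\title{Uniqueness of tangent flows with conical and cylindrical ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
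A multiplicity one tangent flow of a mean curvature flow is known to be unique when its self-shrinker is compact, a round cylinder, or asymptotically conical, and also at the first singular time of an embedded surface in $\RR^3$. We prove uniqueness, in every dimension and for integral Brakke flows, whenever each end of the shrinker is asymptotic to a smooth cone or to a round cylinder $\SS^{n-1}\times\RR$.

It follows that the inner and outer flows of a closed embedded surface in $\RR^3$ have unique tangent flows at all singular times. The main new ingredient is that the Stokes constant of the rotationally symmetric translator equation is non-zero in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniqueness of tangent flows}
Huisken's monotonicity formula \cite{Hu} shows that the blow-ups of a mean curvature flow about a fixed point subconverge to self-similar shrinking flows. It does not say whether the limit depends on the subsequence. For a smooth shrinker $\Sigma$ of multiplicity one, uniqueness was proved by Schulze \cite{Sch} when $\Sigma$ is compact, by Colding--Minicozzi \cite{CM} when it is a round cylinder, and by Chodosh--Schulze \cite{CS} when it is asymptotically conical. A recent preprint of OpenAI \cite{OAI} proves uniqueness at the first singular time of a closed embedded surface in $\RR^3$, where $\Sigma$ may have both conical and cylindrical ends.

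We treat such shrinkers in all dimensions, and for flows that need not be smooth before the singular time.

\begin{theo}[Uniqueness]\label{thm:main}
Let $\Sigma^n\subset\RR^{n+1}$, $n\ge2$, be a self-shrinker with conical and cylindrical ends (Definition \ref{def:ends}). Let $\cM$ be an integral $n$-Brakke flow of bounded entropy, defined for small negative times. If the multiplicity one flow $\sqrt{-t}\,\Sigma$ is a tangent flow of $\cM$ at $(0,0)$, then it is the only tangent flow there.
\end{theo}

The rescaled flow converges at a polynomial rate in the rescaled time; see Section \ref{sec:rate}. The case without cylindrical ends is the theorem of \cite{CS}.

The natural general statement is uniqueness for every smooth shrinker of multiplicity one. For the tangent flows of surfaces in Corollary \ref{cor:R3} below, Theorem \ref{thm:main} covers all cases. For $n\ge3$ we do not obtain the general statement: we say nothing about ends modeled on $\Gamma\times\RR$ with $\Gamma$ not a round sphere.

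\subsection{Surfaces, and shrinkers near $\Sigma$}
Bamler--Kleiner \cite{BK} introduced almost regular flows, which continue through singularities. They showed, building on Wang \cite{Wa}, that the tangent flows of these flows satisfy the hypotheses of Theorem \ref{thm:main}.

\begin{coro}\label{cor:R3}
A bounded almost regular flow in $\RR^3$ has a unique backward tangent flow at every point after its initial time. This applies at all singular times of the inner and outer flows of a closed embedded surface, and of its level set flow if that does not fatten.
\end{coro}

Ilmanen \cite{Il} conjectured that an embedded shrinker in $\RR^3$ with a cylindrical end is a cylinder, and we know of no other embedded example in any dimension. Our proof gives a weaker rigidity statement, which for $\Sigma=\SS^{n-1}\times\RR$ is contained in \cite{CIM}.

\begin{coro}\label{cor:rigid}
Let $\Sigma$ be as in Theorem \ref{thm:main}. Let $\Sigma_i$ be smooth properly embedded shrinkers of uniformly bounded entropy that converge to $\Sigma$ locally smoothly with multiplicity one. For large $i$, $\Sigma_i$ is diffeomorphic to $\Sigma$, has the same Gaussian area, and has a cylindrical end for each cylindrical end of $\Sigma$. In particular, a non-compact $\Sigma$ is not a limit of closed shrinkers.
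\end{coro}

\subsection{Related results}
Lee--Zhao \cite{LZ} extended \cite{CS} to higher codimension. Zhu \cite{Zhu} treated cylinders over Abresch--Langer curves. Fang--Han \cite{FH1,FH2} study tangent flows modeled on minimal cones and on cylinders over them. Colding--Minicozzi \cite{CM26} use uniqueness at the first singular time to bound the Hessian of the level set function in $\RR^3$.

\subsection{Idea of the proof of Theorem \ref{thm:main}}
As in \cite{Si,Sch,CM,CS}, we prove a \L ojasiewicz--Simon inequality for the Gaussian area. Put $k=n-1$, and let $t$ be a quarter of the squared distance along the axis of a cylindrical end. To leading order the shrinker equation has the solutions
\[
R^2=2k(1+at)
\]
for the radius $R$. The end opens into a cone if $a>0$, and closes at $t_*=-1/a$ if $a<0$. The Gaussian area is not analytic in $a$, so Simon's reduction yields only a formal power series $\hat f$. This suffices if $a$ vanishes along every formal arc of critical points of $\hat f$.

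To prove that it does, we solve the shrinker equation along complex $t$-contours that pass on either side of $t_*$. Near $t_*$ the solutions look like rotationally symmetric translators. The two Gaussian areas differ by $t_*^{-n/2}e^{-t_*}$ times a Stokes constant of the translator equation. If this constant is non-zero, $\hat f$ cannot be constant along an arc on which $a\neq0$.

This strategy is due to \cite{OAI}, where it is carried out for $n=2$. That includes the exclusion of formal arcs by lateral contours, the computation of the phase to second order, and the use of the real Nullstellensatz. We also follow \cite{OAI} in choosing the graphical radius from all earlier drops of the Gaussian area, within the extension and improvement scheme of \cite{CM,CS}. We use no result of \cite{OAI}, and we set up the analysis differently, by solving each end separately and matching it to the core.

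The new difficulty for general $n$ is the Stokes constant. Its sign changes with $n$, so there is no sign that persists in all dimensions. In Theorem \ref{thm:stokes} we compare the lateral translator with the bowl soliton along a complex path on which their tangent angles differ by a real number. This confines the phase of their difference to the open interval $(\frac{(k-1)\pi}2,\frac{k\pi}2)$. Since $k$ is an integer, the difference is not real, and its imaginary part gives the Stokes constant.

\subsection{Organization of the paper}
Section \ref{sec:prelim} records the equation on the ends, Section \ref{sec:lin} the linear estimates, and Section \ref{sec:ends} the solutions along contours. Section \ref{sec:stokes}, which is independent of the others, treats the Stokes constant. Section \ref{sec:jump} computes the jump of the Gaussian area, and Section \ref{sec:red} shows that cylindrical ends do not open. We prove the \L ojasiewicz--Simon inequality in Section \ref{sec:loj} and the main results in Section \ref{sec:unique}. Appendix \ref{app} states the results that we quote.

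\section{Geometric preliminaries}\label{sec:prelim}

Throughout, $k=n-1$, $X$ is the position vector, $\rho=e^{-|X|^2/4}$, $F(M)=\int_M\rho$, and $\phi=\vec H+\frac12X^\perp$. Shrinkers are the solutions of $\phi=0$. We write $\mathrm{II}$ for the second fundamental form.

\begin{defi}\label{def:ends}
A smooth properly embedded shrinker $\Sigma$ \emph{has conical and cylindrical ends} if outside a compact set it is a disjoint union of finitely many ends $E$, with pairwise disjoint links $\Gamma_E\subset\SS^n$, each of one of the following types.
\begin{enumerate}
\item $\Gamma_E$ is a smooth closed embedded hypersurface, and $\lambda E$ converges to the cone over $\Gamma_E$ as $\lambda\searrow0$, smoothly and with multiplicity one on compact subsets of $\RR^{n+1}\setminus\{0\}$.
\item $\Gamma_E=\{v\}$, and $E$ is a graph over a half of the cylinder $\SS^k(\sqrt{2k})\times\RR v$, of a function that tends to zero with all its derivatives in the direction $v$.
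\end{enumerate}
\end{defi}

Fix such a $\Sigma$. We use complex immersions of real manifolds into $\CC^{n+1}$. Their geometry is defined with the bilinear extension of the Euclidean product, and square roots are chosen by continuity. The first variation formula remains valid. In particular, \emph{the variation of $F$ in a family of solutions of $\phi=0$ is a boundary integral}, even if the parametrization varies.

\subsection{Conical ends}
Let $\mathbf n$ be the normal of $\Gamma=\Gamma_E$ in $\SS^n$. We write
\[
X=2\sqrt t\,(\theta\cos y+\mathbf n(\theta)\sin y),\qquad y=y_\Sigma+u,\qquad\theta\in\Gamma,
\]
where $y_\Sigma$ describes $\Sigma$, and we put $w=4t^2$ and $A=1-\Delta_\Gamma$. The Gaussian area element is $2^ke^{-t}t^{(k-1)/2}J(1+|\nabla y|_y^2+wy_t^2)^{1/2}$, where $J$ and $|\cdot|_y$ are the density and metric of the hypersurface parallel to $\Gamma$ at distance $y$. The Euler--Lagrange equation is therefore $\cE(u)=0$, where
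\begin{equation}\label{eq:cone}
\cE(u)=w(y_{tt}-y_t)+\Delta y+\beta_1(y,\nabla y,\nabla^2y)+t^{-1}\beta_2(y,\nabla y,\nabla^2y,wy_t,w^{1/2}\nabla y_t,wy_{tt}).
\end{equation}
The $\beta_i$ are analytic in these arguments and smooth in $\theta$, uniformly for large $t$. The function $\beta_1$ is affine in $\nabla^2y$, with a coefficient that vanishes at $y=\nabla y=0$. All $(t\partial_t)^i\nabla^jy_\Sigma$ tend to zero, so the equation shows that $w\,\partial_ty_\Sigma$ and its angular derivatives are bounded.

\subsection{Cylindrical ends}
For $\xi\in v^\perp\otimes\CC$ let $\mathsf R_\xi$ be the infinitesimal rotation taking $v$ to $\xi$. Given $a\in\CC$ and a large $t_0$, we write
\[
X=\exp\big((1-e^{t_0-t})\mathsf R_\xi\big)(R\theta+2\sqrt t\,v),\qquad R=\sqrt{2k(1+at)}\,e^u,\qquad\theta\in\SS^k.
\]
For $a=\xi=0$, $\Sigma$ is given by a function $u_\Sigma$. Put
\[
w=t(1+at),\qquad D=w\partial_t,\qquad A=-\tfrac1{2k}\Delta_{\SS^k}-1 .
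\]
The eigenvalues of $A$ are $-1$ and $-\frac12$, whose eigenfunctions we call the \emph{low modes}, and numbers $\ge\frac1k$. For $\xi=0$ the shrinker equation, multiplied by a non-vanishing factor, is $\cE(u)=0$ with
\begin{equation}\label{eq:cyl}
\begin{split}
\cE(u)={}&-Du+\frac{1-e^{-2u}}2+\frac{e^{-2u}}{2k}(\Delta u+|\nabla u|^2)+Z_0\\
&-\frac{\frac{e^{-2u}}{2k}\big(\nabla^2u(\nabla u,\nabla u)+|\nabla u|^4+|\nabla u|^2\big)+2\langle Z_1,\nabla u\rangle+2ke^{2u}Z_2Z_0}{1+|\nabla u|^2+2ke^{2u}Z_2}.
\end{split}
\end{equation}
Here, with $l=D\log R=\frac{at}2+Du$,
\[
wZ_0=D^2u+(Du)^2-\tfrac{1+at}2Du+\tfrac{at}4,\qquad wZ_1=l(\nabla Du+l\nabla u),\qquad wZ_2=l^2 .
\]
Thus $a$ and $t$ enter only through $1/w$, $at/w$ and $(at)^2/w$. We always have $|at|\le2$ and $|w|\ge1$. The rotation leaves $X\cdot X$ unchanged, and its $t$-derivative decays exponentially. So it only adds to $\cE$ terms with coefficients $O(|\xi||t|^Ce^{-\Re(t-t_0)})$, which we include in $\cE$.

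We cut $\Sigma$ along the sections $t=t_0$ and call the compact piece $\Sigma_0$ the \emph{core}. The \emph{trace} of a nearby hypersurface on a section is $h=y-y_\Sigma$, respectively $h=\log(R/R_\Sigma)$. It does not depend on $a$ or $\xi$.

\section{Linear estimates in weighted spaces}\label{sec:lin}

Fix $\nu>n+2$. On $\Gamma$ or $\SS^k$, let $\Pi_j$ project onto the eigenfunctions of $1-\Delta$ with eigenvalues in $[4^j,4^{j+1})$. Let $B^\sigma$ be the Besov space with norm $\|f\|_\sigma=\sup_j2^{j\sigma}\|\Pi_jf\|_{L^2}$. It is a real interpolation space between Sobolev spaces, and a Banach algebra for $\sigma\ge\nu$. We use it because it gives maximal regularity in supremum norms, as in \cite{DG}.

A \emph{contour} is a polygonal path in the $t$-plane from an entrance $t_0$ to an exit $t_1$, or a ray. Derivatives in $t$ are taken along the path, and $u,u_t$ are continuous at the corners. On conical ends we only use real contours. A contour is \emph{$\kappa$-admissible} if
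\[
\Re dt\ge\kappa|dt|,\qquad\Re(dt/w)\ge\kappa|dt/w| .
\]
A positive function $\omega$ on it is a \emph{steep weight} if $\frac98\Re(dt/w)\le d\log\omega\le\frac12\Re dt$. Put
\[
|u|_t=\|u\|_{\nu+2}+|w|^{1/2}\|u_t\|_{\nu+1}+|w|\big(\|u_t\|_\nu+\|u_{tt}\|_\nu\big),\qquad\|u\|_\omega=\sup\omega^{-1}|u|_t .
\]
For right hand sides, $\|f\|_\omega=\sup\omega^{-1}\|f\|_\nu$. The model operator and the exit condition are
\[
Pu=w(u_{tt}-u_t)-Au,\qquad Bu=w\mu_+(u_t-\mu_-u)\big|_{t_1},\qquad\mu_\pm=\tfrac12\big(1\pm\sqrt{1+4A/w}\big).
\]
Note that $\|Bu\|_\nu\le C|u|_{t_1}$. On a ray there is no exit condition. Let $\gamma=\frac1{4k}$.

\begin{lemm}\label{lem:lin}
Consider a $\kappa$-admissible contour on which $|w|$ and $|w/w'|$ are large in terms of $\kappa$.
\begin{enumerate}
\item For a steep weight, $Pu$, $u(t_0)$ and $Bu$ can be prescribed arbitrarily, and
\begin{equation}\label{eq:lin}
\|u\|_\omega\le C(\kappa)\big(\|Pu\|_\omega+\|u(t_0)\|_{\nu+2}/\omega(t_0)+\|Bu\|_\nu/\omega(t_1)\big).
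\end{equation}
\item On a ray in a cylindrical end with $a=0$, the same holds for $\omega=|t|^\beta$, $\beta\in\{-\gamma,0,1-\frac\gamma2\}$, if only the modes with eigenvalue $\lambda>-\beta$ are prescribed at the entrance.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider an eigenvalue $\lambda$ of $A$. We have $\mu_++\mu_-=1$, $w\mu_+\mu_-=-\lambda$ and $|\mu_+|\asymp1+|\lambda/w|^{1/2}$. If $\lambda>0$, then $\arg(-\mu_-)$ lies between $-\arg w$ and $-\frac12\arg w$, so admissibility gives $-\Re(\mu_-dt)\ge c|\mu_-dt|$. For bounded $\lambda$ we have $\mu_-=-\frac\lambda w(1+O(w^{-1}))$. Hence
\[
\Re(\mu_+dt)-d\log\omega\ge c|\mu_+dt|,\qquad d\log\omega-\Re(\mu_-dt)\ge c|\mu_-dt| .
\]
The only exception is that in (2), for $\lambda<-\beta$, the left side of the second inequality is $\le-c|\mu_-dt|$.

The operator $\tilde P=w(\partial_t-\mu_+)(\partial_t-\mu_-)$ differs from $P$ by $w\mu_-'=O(|\lambda w'/w|)$. This is a small perturbation, so it suffices to solve $\tilde Pu=f$. Normalize the right side of \eqref{eq:lin} to be one. Integrate $v_t-\mu_+v=f/w$ backwards from the exit. Since $|w\mu_+|$ varies slowly, this gives
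\[
|v|\le C\omega/|w\mu_+|=C\omega|\mu_-/\lambda| .
\]
Next integrate $u_t-\mu_-u=v$ forwards from the entrance, or backwards from infinity for the exceptional modes. This gives $|\lambda u|\le C\omega$, and then $|w\mu_+u_t|\le C\omega$. The equation bounds $wu_{tt}$. On the range of $\Pi_j$ the kernels of these integrals have a common majorant with the same properties. So the estimates hold in $L^2$ for $\Pi_ju$, uniformly in $j$.
\end{proof}

All our contours are $\frac1{10}$-admissible, except possibly on a final part. There they are only $\kappa$-admissible, but $|w|$ is as large as we please in terms of $\kappa$. We call $u$ \emph{small} if $|u|_t\le r_0$ on the first part and $|u|_t\le r(\kappa)$ on the final part.

\begin{lemm}\label{lem:nonlin}
One can choose $t_0$ and $r_0$ depending only on $\Sigma$, and $r(\kappa)>0$, so that the following hold when $\xi$ is small and $|w|\ge t_0/2$.
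\begin{enumerate}
\item If $u$ and $v$ are small, \eqref{eq:lin} holds for $u-v$, with $\cE(u)-\cE(v)$ in place of $P(u-v)$.
\item Suppose that $2U$ is small, $\|\cE(U)\|_\omega\le1$, and $\omega$ is sufficiently small. If entrance and exit data differ from those of $U$ by at most $\omega$, then there is a small solution of $\cE(u)=0$ with these data, and $\|u-U\|_\omega\le C$.
\end{enumerate}
Small solutions depend holomorphically on the data, on $a$ and $\xi$, and on the vertices of the contour. The same statements hold in the setting of Lemma \ref{lem:lin}(2), and for the linearized equation.
\end{lemm}

\begin{proof}
On a cylindrical end, \eqref{eq:cyl} gives
\[
\|\cE(u)-\cE(v)-P(u-v)\|_\nu\le C\big(|u|_t+|v|_t+|w|^{-1}+|\xi||t|^Ce^{-\Re(t-t_0)}\big)|u-v|_t .
\]
On a conical end, \eqref{eq:cone} gives the same with a coefficient $C(|u|_t+|v|_t)+o(1)$ as $t_0\to\infty$, plus a term $C\|u-v\|_{\nu+1}$. If $u-v$ vanishes at the entrance, then integration in $t$ gives $\|u-v\|_\nu\le Ct_0^{-1}\omega\|u-v\|_\omega$. By interpolation the extra term is then at most $Ct_0^{-1/2}\omega\|u-v\|_\omega$. Non-zero entrance data only add a multiple of their norm.

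So both assertions follow from the contraction principle. The Green's operator is given by explicit integrals, which are holomorphic in all parameters once they are pulled back to a fixed interval.

It remains to see that $t_0$ and $r_0$ do not depend on $\kappa$. A source for $\tilde P$ supported in the first part produces there a solution that is bounded with the constant $C(\frac1{10})$. We therefore run the contraction on sources, and multiply their norm on the final part by $C(\kappa)$. It then suffices that the perturbation be small in terms of $C(\frac1{10})$ on the first part, and in terms of $C(\kappa)$ on the final part.
\end{proof}

We enlarge $t_0$ once more in Lemma \ref{lem:approx}, and take it so large that the core contains the ball fixed at the start of Section \ref{sec:red}. From now on constants may depend on $t_0$.

\section{Solving the shrinker equation on the ends}\label{sec:ends}

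\subsection{Approximate solutions on a cylindrical end}
Put
\[
\Xi=t_0+\frac{t-t_0}{1+at},\qquad b=|a^2\Xi| .
\]
Then $D=\Xi\partial_\Xi$ and $d\log|\Xi|=\Re(dt/w)$. With $\Xi_\flat=\Xi/(1+at_0)$,
\begin{equation}\label{eq:coef}
1/w=\Xi_\flat^{-1}-2a+a^2\Xi_\flat,\qquad at/w=a-a^2\Xi_\flat,\qquad(at)^2/w=a^2\Xi_\flat .
\end{equation}
Let $h'\in B^{\nu+2}$ denote a function without low modes, and let $\ell\in\CC$.

\begin{lemm}\label{lem:approx}
For small $(\xi,h')$ there are functions $u_0,u_1,u_2$, holomorphic in $(\xi,h')$ and in the sector $|\arg(\Xi-t_0)|<\frac\pi4$, and real for real arguments, with the following properties. We have $u_0=u_\Sigma$ for $(\xi,h')=0$, the function $u_2$ is affine in $\ell$, and
\[
u_0=O(|\Xi|^{-\gamma}),\qquad u_1=O(1),\qquad u_2=-\tfrac14\Xi(\log\Xi+\ell)+O\big((1+|\ell|)|\Xi|^{1-\gamma/2}\big).
\]
Put $U=u_0+au_1+a^2u_2$. Along a contour with $|\arg(\Xi-t_0)|\le\frac\pi8$, on which $b$ is small and $|\log\Xi+\ell|\le C|\log b|$, we have $\|\cE(U)\|_\nu\le Cb^{5/4}$.
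\end{lemm}

\begin{proof}
By Definition \ref{def:ends} and the equation, $|u_\Sigma|_t\to0$ as $t\to\infty$. Take $a=0$. On each ray in the sector, solve $\cE(u_0)=0$ with the weight $|t/t_0|^{-\gamma}$, prescribing the high modes at the entrance to be those of $u_\Sigma$ plus $h'$. Uniqueness for the weight $1$ shows that $u_0=u_\Sigma$ when $(\xi,h')=0$.

The solution on the ray $t_0+\zeta\RR_+$ is holomorphic in $\zeta$, and rescaling $\zeta$ only reparametrizes it. So $u_0$ is holomorphic in the sector. By Cauchy's estimate, every $D^ju_0$ satisfies the same bound in $B^{\nu+2}$ on smaller sectors, for $|\Xi|\ge2t_0$. The same will apply to $u_1$ and $u_2$.

Now expand $\cE(U)$ in $a$ at fixed $\Xi$, using \eqref{eq:coef}. Let $L_0$ be the linearization at $u_0$. It differs from $P$ by terms with coefficients $O(|\Xi|^{-\gamma})$. At first order we get $L_0u_1=O(1)$, which we solve with the weight $1$. At second order, the term $at/4w$ of $Z_0$ gives
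\[
L_0u_2=\tfrac14\Xi+O(|\Xi|^{1-\gamma}).
\]
Since $P(\Xi(\log\Xi+\ell))=1-\Xi$, we subtract the explicit term and solve for the rest with the weight $|\Xi|^{1-\gamma/2}$. In both cases we prescribe zero entrance data.

Along the contour $|\ell|\le C(|\log b|+\log|\Xi|)$, so $a^2u_2=O(b^{7/8})$. The expression \eqref{eq:cyl} is holomorphic, with uniform bounds, in the jet of $u$ and the three functions \eqref{eq:coef}. Taylor's formula gives
\[
\cE(U)=O(|a|^3+|a|b^{7/8}+b^{7/4})=O(b^{5/4}).
\]
The rotation terms decay exponentially, together with their $a$-derivatives, where $|a\Xi|$ is small. Elsewhere they are smaller than any power of $a$.
\end{proof}

Let $H_\ell(a,\xi,h')$ be the trace of the hypersurface given by $U$. Then $H_\ell-H_0$ is $\ell a^2$ times a holomorphic function of $(\xi,h')$.

We claim that $H_0$ is biholomorphic near $0$. Its high modes equal $h'$, and the low modes have dimension $1+n$, so it suffices to show that $dH_0(0)$ is injective. An element $(a,\xi,h')$ of the kernel gives a Jacobi field of polynomial growth on the end that vanishes at the entrance. Such a field is zero by \eqref{eq:coercive} below. But it grows like $at$ unless $a=0$, and then like $\sqrt t\,\langle\xi,\theta\rangle$ unless $\xi=0$. This proves the claim.

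We can thus use $(a,\xi,h')=H_0^{-1}(h)$ as coordinates on traces. We call $a(h)$ the \emph{opening} of $h$.

\subsection{Solutions along contours}
Let $\Xi_1$ be the value of $\Xi$ at the exit. We call an admissible contour \emph{controlled}, for given $a$ and $\ell$, if
\begin{itemize}
\item $|at|\le2$, $|\Xi_1|$ is large, and $|a^2\Xi_1|$ is small;
\item $|\arg(\Xi-t_0)|\le\frac\pi8$ as long as $|\Xi|\le c|\Xi_1|$;
\item $|\ell|\le C\log|\Xi_1|$, and $|\log\Xi+\ell|\le C|\log b|$ along the contour.
\end{itemize}
Here ``large'' and ``small'' depend on $c$, $C$ and $\kappa$. On a stretch where $|\Xi|\asymp c|\Xi_1|$, cut off all of $U$ except the term $-\frac14a^2\Xi(\log\Xi+\ell)$. Call the result $\hat U$. This creates an error $O(|\Xi_1|^{-\gamma/3})$ in the equation, supported where $|\Xi|\ge c'|\Xi_1|$. By Lemma \ref{lem:nonlin}, for each sufficiently small $g\in B^\nu$ there is a unique small solution with trace $H_\ell(a,\xi,h')$ and $Bu=g$. It satisfies
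\begin{equation}\label{eq:sol}
|u-\hat U|_t\le Cb^{5/4}+C\big(|\Xi_1|^{-\gamma/3}+\|g-B\hat U\|_\nu\big)|\Xi/\Xi_1|^2 .
\end{equation}
On a conical end we solve on $[t_0,T]$, $T\le\infty$, with small trace $h$ and small $g$. We start from $U=0$ and use the bounded steep weight $\exp(\frac98\int dt/w)$. Unless we say otherwise, $g=0$ and $\ell=0$.

Let $S(h)$ be the Gaussian area of the solution. Its first variation is
\begin{equation}\label{eq:var}
\delta S=\langle\cD(h),\delta h\rangle+\text{(exit term)},
\end{equation}
where the \emph{momentum} $\cD(h)\in B^{\nu+1}$ is an analytic expression in $h$, $\nabla h$, $u_t(t_0)$, $a$ and $\xi$. The exit term is $|t_1|^Ce^{-\Re t_1}$ times the variation of the immersion at the exit.

On a cylindrical end with $a,\xi$ fixed we need a sharper bound. As $R^2=2kwe^{2u}/t$, the Lagrangian and its derivative in $u_t$ are $O(|w|^{k/2}|t|^{-n/2}e^{-\Re t})$. So the exit term is at most
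\begin{equation}\label{eq:exit}
C|w(t_1)|^{k/2}|t_1|^{-n/2}e^{-\Re t_1}\big(|\delta t_1|+\|\delta u(t_1)\|_\nu\big).
\end{equation}
We always bound $\delta u(t_1)$ by Cauchy's estimate in the parameter that varies. In particular, at fixed $h$, we can change $g$ or $\ell$, or move the vertices through controlled contours, at a cost $O(|t_1|^Ce^{-\Re t_1})$. Here $t_1$ is the worst exit that occurs.

\subsection{Real contours and formal series}
Write $u_T,S_T,\cD_T$ for the objects on $[t_0,T]$. For each $\eps>0$ and large $T$ they are defined when $|aT|\le2$ and $\Re(aT)\ge-1+\eps$. If $T\le T'$, then $u_{T'}$ restricts to a solution on $[t_0,T]$ with another exit datum. Lemma \ref{lem:nonlin}(1) with $\omega=e^{t/2}$, together with \eqref{eq:var}, gives
\begin{equation}\label{eq:TT}
|u_T-u_{T'}|_t\le Ce^{(t-T)/2},\qquad\|\cD_T-\cD_{T'}\|_{\nu+1}\le Ce^{-T/2},\qquad|S_T-S_{T'}|\le T^Ce^{-T}.
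\end{equation}
The same holds on conical ends.

By Cauchy's estimate on $|a|\le\frac1{4T}$, the $j$-th Taylor coefficients in $a$ of $\cD_T$ and $\cD_{2T}$ differ by $O(T^je^{-T/2})$, and similarly for $S$. So these coefficients converge as $T\to\infty$, to holomorphic functions of $(\xi,h')$. Let $\cD^N$ and $S^N$ be the resulting Taylor polynomials of degree $N-1$. On a conical end let $\cD^N=\cD_\infty$, $S^N=S_\infty$ and $a=0$. For $N\ge2$,
\begin{gather}
\|\cD_T-\cD^N\|_{\nu+1}\le C_N(|a|^N+e^{-T/2}),\qquad|S_T-S^N|\le C_N(|a|^N+T^Ce^{-T}),\label{eq:taylor}\\
dS^N=\langle\cD^N,\cdot\rangle+O(|a|^{N-1}).\label{eq:dS}
\end{gather}
For \eqref{eq:taylor}, replace $T$ by $\min\{T,|a|^{-1/2}\}$ using \eqref{eq:TT}, and then expand to order $2N$. For \eqref{eq:dS}, let $T\to\infty$ in the Taylor coefficients of \eqref{eq:var}.

\section{The Stokes constant of the translator equation}\label{sec:stokes}

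A rotationally symmetric translator is a critical point of $\int e^zr^k\,ds$. If $p=dz/dr=\tan\psi$, its equation is
\begin{equation}\label{eq:trans}
\frac{d\psi}{dr}=1-\frac{kp}r .
\end{equation}
Its real asymptotics are studied in \cite{CSS}. Put $\varrho=r/k$, $Y=r^2/2k$ and $p=\varrho(1-m)$. Then
\[
m_Y+m=2m^2-m^3+\frac{1-(k+1)m}{2Y}.
\]
For large $L$, the domain $-\frac\pi4<\arg(Y-iL)<\frac{5\pi}4$ stays far from $0$, and it contains the ray of direction $e^{3\pi i/4}$ from each of its points. Integrating along these rays, the contraction principle gives a holomorphic solution $m=\frac1{2Y}+O(Y^{-2})$. It is real on the negative axis, since a small bounded solution there is unique.

We call this the \emph{lateral solution} $\psi^+$, and we call its conjugate $\psi^-(r)=\overline{\psi^+(\bar r)}$. Normalize $z=Y-\frac12\log Y+O(Y^{-1})$. Writing $r=\sqrt{2kz}\,e^u$, we obtain functions
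\begin{equation}\label{eq:uinf}
u^\pm_\infty(z)=\frac{\log z}{4z}+O\Big(\frac{\log^2z}{z^2}\Big),\qquad-\frac\pi8<\pm\arg z<\frac{3\pi}4 .
\end{equation}

\begin{theo}\label{thm:stokes}
For every integer $k\ge1$, the limit
\[
\mathfrak s_k=\lim_{r\to+\infty}e^zr^k\cos\psi^+\cdot(\psi^+-\psi^-)
\]
exists and is non-zero.
\end{theo}

We use $\Phi=k\log r+z+\log\cos\psi$, plus a real constant, as the independent variable. Since $d\Phi=(1+p^2)\,dr/\varrho$, equation \eqref{eq:trans} becomes
\begin{equation}\label{eq:sys}
\varrho'=\frac{\varrho}{k(1+p^2)},\qquad p'=\varrho-p .
\end{equation}
The function $G=k(\frac12\varrho^2+\log\varrho)-\log(1+p^2)$ satisfies $G'=1+(\varrho-p)^2/(1+p^2)$. Let $\cQ$ be the open first quadrant.

\begin{lemm}\label{lem:quad}
Consider a holomorphic solution of \eqref{eq:sys} on the far left of the lines $\Im\Phi=\eta$, for $\eta$ in an open interval $I$. Suppose that it grows at most polynomially there and that $\varrho\in\cQ$. Continue it along each line for as long as $\varrho\in\cQ$, and let $\Omega$ be the set swept out.
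\begin{enumerate}
\item $\Omega$ is open, the solution is holomorphic on it, and $p\in\cQ$ there. A line can leave $\Omega$ only because $\varrho$ crosses the positive real axis transversally.
\item If one line lies in $\Omega$, so do all higher lines in $I$. On these lines $\varrho^2\sim2\Phi/k$, $p-\varrho=O(\varrho^{-1})$, and $\Phi-G$ tends to a constant independent of $\eta$, locally uniformly in $\eta$.
\item The conclusion of (2) also holds on all lines, and on the lower edge of the strip, if the solution extends to that edge and is real and positive there.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $p(\Phi)=\int_{-\infty}^0e^x\varrho(\Phi+x)\,dx$, so $p\in\cQ$ up to and including the first point where $\varrho$ leaves $\cQ$. Hence $\varphi=\arg\varrho$ has $\varphi'<0$. Since $|1+p^2|\ge(\Re p)^2$, no singularity forms in finite time. This proves (1).

Take a line in $\Omega$, or the real edge. For $\Re\Phi\ge0$, both $\varrho$ and $p$ stay in a sector $0\le\arg\le\varphi_0<\frac\pi2$. So $(\log\varrho)'$ lies in the sector $-2\varphi_0\le\arg\le0$, and
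\[
(\log|\varrho|-C\varphi)'\ge c/(1+|p|^2).
\]
If $\varrho$ were bounded, $p$ would be too, contradicting this inequality. So $|\varrho|\to\infty$. It follows in turn that $|p|\to\infty$, $(\log\varrho)'\to0$, $p/\varrho\to1$ and $(\varrho^2)'\to2/k$. Thus the solution enters
\[
\cT=\{|\varrho|>L,\ |\arg\varrho|<\pi/8,\ |p/\varrho-1|<1/10\}.
\]
For large $L$ this set is forward invariant, because $(p/\varrho-1)'=-(p/\varrho-1)+O(\varrho^{-2})$ and $|\frac k2(\varrho^2)'-1|<\frac13$ on it. In $\cT$ we get $p-\varrho=O(\varrho^{-1})$ and $(\Phi-G)'=O(\Phi^{-2})$, which gives the asymptotics.

Nearby lines also enter $\cT$, and there $\partial_\eta\varphi=\Re\frac1{k(1+p^2)}>0$. So slightly higher lines have $\varphi>0$ on the far right. On the remaining compact stretch they have $\varphi>0$ by continuity or, for the real edge, because $\partial_\eta\varphi>0$ on it. Hence they lie in $\Omega$. Finally, by transversality, a limit in $I$ of lines in $\Omega$ lies in $\Omega$. This proves (2) and (3).
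\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stokes}]
\emph{Step 1: two solutions.} The bowl soliton $\psi_0$ is odd and holomorphic at $r=0$, and $e^{\Phi_0/k}$ is a real local coordinate there. By Lemma \ref{lem:quad}(3) it extends to the strip $0\le\Im\Phi_0<\frac{k\pi}2$, with $\varrho,p_0\in\cQ$ in the interior. Normalize its variable $\Phi_0$, and the variable $\Phi_+$ of the lateral solution, so that $\Phi-G\to0$ at infinity.

For $r=i\varsigma$ and $p=i\mathsf p$, equation \eqref{eq:trans} reads
\[
d\mathsf p/d\varsigma=(1-\mathsf p^2)(1-k\mathsf p/\varsigma).
\]
The bowl has $0<\mathsf p_0<1$ for all $\varsigma>0$, with $\mathsf p_0(0)=0$, and $\mathsf p_0$ increases for $\varsigma>k$. The lateral solution has $\mathsf p_+>\max\{1,\varsigma/k\}$ for large $\varsigma$. This inequality persists as $\varsigma$ decreases, so $\mathsf p_+$ exists and is increasing on $(0,\infty)$. Along the imaginary axis,
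\[
\Im\Phi_0=\tfrac{k\pi}2,\qquad\Im\Phi_+=\tfrac{(k-2)\pi}2,
\]
the latter because $\Im\log(1+p_+^2)=\pi$ there. Both solutions are horizontal continuations from $\Re\Phi=-\infty$.

For the lateral solution, $\partial_\eta\arg\varrho<0$ on this line and on the far left. So Lemma \ref{lem:quad} applies with $I=(\frac{(k-2)\pi}2,\infty)$. The resulting set $\Omega_+$ contains the points just above each point of the imaginary axis.

The product $\mathsf p_0\mathsf p_+$ runs from $0$ to $\infty$, so it equals $1$ somewhere. At that point $p_+=-1/p_0$, that is, $p_+=\tan(\psi_0+\frac\pi2)$.

\emph{Step 2: a path on which the angles differ by a real number.} Starting from this point, solve
\begin{equation}\label{eq:path}
\frac{d\Phi_0}{d\delta}=p_0-\cot\delta
\end{equation}
as the real variable $\delta$ decreases from $\frac\pi2$ to $0$. Since $\Im p_0>0$, the path enters the strip and $\Im\Phi_0$ decreases. It does not reach the real axis, which is invariant under \eqref{eq:path}. Along it $|p_0|\le C(1+|\Phi_0|^{1/2})$. So the path exists for all $\delta>0$, and $\Phi_0+\log\sin\delta$ tends to a limit $\Psi$ with
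\begin{equation}\label{eq:Psi}
\Im\Psi=\tfrac{k\pi}2-I_0,\qquad I_0=\int_0^{\pi/2}\Im p_0\,d\delta>0 .
\end{equation}

Put $c=\cot\delta$ and $p_+=\tan(\psi_0+\delta)=(cp_0+1)/(c-p_0)$. Then \eqref{eq:path} is equivalent to $d\delta=-(p_+-p_0)\,dr/\varrho$. So $\psi_0+\delta$ solves \eqref{eq:trans} with the same $r$, and it continues the lateral solution along the path. Its variable satisfies
\[
\frac{d\Phi_+}{d\delta}=\frac{1+p_+^2}{1+p_0^2}\,(p_0-c)=-c-p_+,\qquad\Im p_+=\frac{1+c^2}{|c-p_0|^2}\Im p_0>0 .
\]
As $\delta\to0$, therefore, $\Re\Phi_+\to\infty$ and $\Im\Phi_+$ increases to
\[
\eta_\infty=\tfrac{(k-2)\pi}2+I_+,\qquad I_+=\int_0^{\pi/2}\Im p_+\,d\delta<\infty .
\]

\emph{Step 3: identifying the branch.} The path $\Phi_+(\delta)$ starts in $\Omega_+$. At a first point outside $\Omega_+$, Lemma \ref{lem:quad}(1) would make $\varrho$ real. But $\varrho\in\cQ$, as it is also a value of the bowl in its strip. So the path stays in $\Omega_+$, and $p_+\in\cQ$ along it.

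The line $\Im\Phi_+=\eta_\infty$ is a limit of longer and longer half-lines in $\Omega_+$, so it lies in $\Omega_+$. By Lemma \ref{lem:quad}(2), so does the half-plane above it. This half-plane meets the original domain of the lateral solution in a connected set, outside a bounded region. By the identity theorem, the solution reached at the end of the path is $\psi^+$ itself.

Along the path $G(\varrho,p_+)-G(\varrho,p_0)\to0$. Hence $\Phi_+-\Phi_0\to0$ and $\eta_\infty=\Im\Psi$. In other words,
\[
I_0+I_+=\pi .
\]

\emph{Step 4: the phase.} For $c>0$, the inequality $\Re p_+>0$ says that $c(|p_0|^2-1)<(c^2-1)\Re p_0$. As $\Re p_0>0$, it implies $|p_0|^2-1<2c\Re p_0$, which is $|c-p_0|^2<1+c^2$. So $\Im p_+>\Im p_0$ and $I_+>I_0$. Thus $0<I_0<\frac\pi2$, and \eqref{eq:Psi} gives
\[
\tfrac{(k-1)\pi}2<\Im\Psi<\tfrac{k\pi}2 .
\]
Since $k$ is an integer, $\Im e^\Psi\ne0$.

Finally, $\delta=\psi^+-\psi_0$, taken at equal $r$, solves \eqref{eq:path} on the far right of the strip. There $d\log\delta/d\Phi_0=-1+o(1)$. Moving vertically from the path to the real axis, we get $\psi^+-\psi_0=(e^\Psi+o(1))e^{-\Phi_0}$ for real $r\to\infty$. The bowl is real there, so $\mathfrak s_k$ is a positive multiple of $2i\Im e^\Psi$.
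\end{proof}

Integrating from infinity and using the equation, we also find that $u_\infty^+-u_\infty^-$ and its derivatives are $O(z^Ce^{-z})$ for real $z\to\infty$.

\section{The jump of the Gaussian area}\label{sec:jump}

Fix a cylindrical end. For $\mu\in[0,1]$ let $C^\pm(c,W,\mu)$ be the contour with vertices
\[
t_0,\qquad c-W(10\pm2i\mu),\qquad c-W(1\pm2i),\qquad c-\tfrac14W(-1\pm3i).
\]
Write $t_*=-1/a$, so that $w=t(t_*-t)/t_*$. Along these contours the angle between $dt$ and $c-t$ is less than $77^\circ$. So there is a small $W_0>0$ such that they are $\frac1{10}$-admissible whenever $W$ is large, $W\le2W_0|c|$, $|\arg c|\le W_0$ and $|t_*-c|\le W/100$. They are controlled if $|\ell+2\log t_*|\le1$. When $W\ge c'|t_*|$, they are also controlled for all $|\ell|\le C\log|t_*|$.

For large $\zeta_0>0$, let $S^\pm$ and $\cD^\pm$ be the Gaussian area and momentum on $C^\pm(\zeta_0,W_0\zeta_0,0)$. The first segment of these contours is real. So, as in \eqref{eq:TT}, $S^\pm$ and $\cD^\pm$ satisfy \eqref{eq:taylor} with $T=\zeta_0/2$.

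\begin{prop}\label{prop:jump}
Fix $0<\vartheta\le W_0/1000$. Let $\zeta_0\to\infty$, and let $h$ satisfy $\|h\|_{\nu+2}\log\zeta_0\to0$ and $|t_a-\zeta_0|\le2\vartheta\zeta_0$, where $t_a=-1/a(h)$.
\begin{enumerate}
\item There is a real number $c_E$, depending only on the end, such that
\[
S^+(h)-S^-(h)=\big(|\SS^k|\,\mathfrak s_k+o(1)\big)\,t_a^{-c_E}e^{-t_a}.
\]
\item Let $\eps>0$ be small and $(1-3\eps)|t_a|\le T\le(1-\frac\eps2)|t_a|$. Then $|S^\pm-S_T|\le e^{-\Re t_a+C\eps\zeta_0}$. If $\pm\Im t_a\ge\vartheta\zeta_0/4$, the bound improves by a factor $e^{-c\zeta_0}$. Here $C$ and $c>0$ do not depend on $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $\ell=-2\log t_a$. The solution of $H_\ell(a_\ell,\xi_\ell,h'_\ell)=h$ has
\[
a_\ell=a-\ell a^2\tilde c(h)+O(|\ell|^2|a|^3),
\]
where $\tilde c$ is holomorphic and $\tilde c(0)$ is real. So $t_*=-1/a_\ell=t_a+2\tilde c(0)\log t_a+o(1)$. With $c_E=\frac n2+2\tilde c(0)$,
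\[
N:=t_*^{-n/2}e^{-t_*}=(1+o(1))\,t_a^{-c_E}e^{-t_a}.
\]

Keeping $h$ fixed, we make four changes. We move $\ell$ from $0$ to the value above, move the center from $\zeta_0$ to $t_*$, shrink the size from $W_0\zeta_0$ to a large constant $W$, and change the exit datum to $Bu^\pm_\infty$. Here $u_\infty^\pm$ is regarded as a function of $z=t_*-t$. The first two changes cost $O(|N|e^{-c\zeta_0})$. By \eqref{eq:exit}, the last two cost $O(|N|W^Ce^{-W/4})$. Let $u^\pm$ be the resulting solutions on $C^\pm(t_*,W,0)$.

On bounded sets of $z$, the Lagrangian divided by $N$ converges to that of the translator, with $r=\sqrt{t_*}R$. So $\cE(u_\infty^\pm)\to0$ there, and also $\hat U\to\frac{\log z}{4z}$. By \eqref{eq:sol} and \eqref{eq:uinf}, at the point of the first segment where $|z|=W'\gg W$ we have
\[
|u^\pm-u_\infty^\pm|_t\le C_WW'^{-5/4}+o(1).
\]
Apply Lemma \ref{lem:nonlin}(1) from this point on, with the weight $|\Xi|^{9/8}\asymp|a^2z|^{-9/8}$. Let $\zeta_0\to\infty$ and then $W'\to\infty$. It follows that $|u^\pm-u^\pm_\infty|_t\to0$ for bounded $z$.

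Along a translator the Lagrangian equals $\frac d{dz}(e^zr^k\sin\psi)$, and its derivative in $r_z$ is $e^zr^k\cos\psi$. Let $[\,\cdot\,]$ denote the difference between the two lateral solutions at $z=10W$. The last two segments of the contours contribute
\[
N|\SS^k|\big([e^zr^k\sin\psi]+O(W^Ce^{-W/4})+o(1)\big)
\]
to the difference of the areas.

The first segment is common to both contours. On it, $u^+$ and $u^-$ are the solutions for two exit data that differ by $O(W^Ce^{-10W})+o(1)$. Join these data by a line segment and use \eqref{eq:var}. The exit value and the exit momentum are holomorphic in the exit datum on a fixed ball, and the latter is $O(|N|W^Ce^{10W})$. So the first segment contributes
\[
N|\SS^k|\big(-e^zr^k\cos\psi\,[r]+O(W^Ce^{-10W})+o(1)\big).
\]
Up to $O(W^Ce^{-10W})$, the two main terms add to
\[
e^zr^k\cos\psi\,\big([\psi]-(1-kp/r)[r]\big).
\]
By \eqref{eq:trans}, the last factor is the difference $\psi^+-\psi^-$ at equal $r$, up to a quadratic error. Letting $W\to\infty$ and using Theorem \ref{thm:stokes} gives (1).

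(2) Take $\ell=0$, so that $t_*=t_a$. By \eqref{eq:TT}, it suffices to deform the contour to a real one, keeping $\Re t_1\ge\Re t_*-C\eps\zeta_0$ in the first case and $\Re t_1\ge\Re t_*+c\zeta_0$ in the second.

In the first case, pass to $C^\pm(t_*,\eps\zeta_0,0)$ and discard the last two segments. Then move the exit vertically to the real axis. The segments that occur are admissible because $\Re(t/t_*)<1$ on them.

In the second case, say with the sign $+$, pass to $C^+(t_*,\frac12\Im t_*,1)$. Its first two segments are real. Rotate the last segment about its initial point, with direction $\beta$ going from $\frac\pi4$ to $0$. Up to the line $\Re t=\Re t_*$ we have $0\le\arg t<\arg t_*$ and $\frac\pi3\le\arg(t_*-t)\le\frac\pi2$. So $0<\arg w-\beta<\frac\pi2$. By compactness these segments remain admissible up to a line $\Re t=\Re t_*+c\zeta_0$.
\end{proof}

\section{The reduced Gaussian area}\label{sec:red}

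\subsection{Matching the core and the ends}
Ecker's inequality \cite{Ec} (see \cite[\S3.4]{CS}) states that
\[
\int_\Sigma|X|^2v^2\rho\le4\int_\Sigma(nv^2+4|\nabla v|^2)\rho .
\]
The curvature of $\Sigma$ is bounded. So, by Rellich's theorem, there is a linear map $\pi$ to some $\RR^d$, given by integration against smooth functions supported in a fixed ball, such that
\begin{equation}\label{eq:coercive}
\int_\Sigma\big(|\nabla v|^2-(|\mathrm{II}|^2+\tfrac12)v^2\big)\rho+|\pi v|^2\ge c\int_\Sigma(|\nabla v|^2+v^2)\rho .
\end{equation}
This ball does not depend on $t_0$, and it lies in the interior of the core.

Describe hypersurfaces near the core by functions $v\in B^{\nu+5/2}(\Sigma_0)$. We use normal graphs on that ball and the coordinates of Section \ref{sec:prelim} near the boundary, so that $v|_{\partial\Sigma_0}=h=(h_E)$. For small $h$ and small $x\in\CC^d$, \eqref{eq:coercive} and the implicit function theorem give a critical point $v(h,x)$ of
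\[
F(v)+\tfrac12(\pi v-x)\cdot(\pi v-x)
\]
with boundary value $h$. Its critical value $S_0(h,x)$ and its boundary momentum $\cD_0(h,x)\in B^{\nu+1}$ are holomorphic, and
\[
dS_0=\langle\cD_0,dh\rangle+(x-\pi v)\cdot dx .
\]

\begin{lemm}\label{lem:match}
For $N\ge2$, the derivative at $0$ of $h\mapsto\cD_0(h,0)+\sum_E\cD_E^N(h_E)$ is an isomorphism $B^{\nu+2}\to B^{\nu+1}$.
\end{lemm}

\begin{proof}
By \eqref{eq:TT} and Cauchy's estimate, the derivatives of the solutions $u_T$ in a direction $h$ converge to a Jacobi field of polynomial growth on each end. Together with the derivative of $v(h,0)$, these form a continuous function on $\Sigma$. It solves the equation of the quadratic form \eqref{eq:coercive} away from $\partial\Sigma_0$. Up to positive factors, our operator sends its trace to the jump of its conormal derivative. By \eqref{eq:coercive}, the operator is injective.

Conversely, the Lax--Milgram theorem gives a solution with any prescribed jump. By elliptic regularity for transmission problems, its trace has one more derivative than the jump in Sobolev norms. The same holds in Besov norms by interpolation. On each end this solution equals the Jacobi field above with the same trace, again by \eqref{eq:coercive}.
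\end{proof}

Let $h_N(x)$ solve $\cD_0+\sum_E\cD_E^N=0$. Define analytic functions near $0\in\RR^d$ by
\[
f_N(x)=S_0(h_N,x)+\sum_ES_E^N(h_N),\qquad a_N(x)=\big(a_E(h_N(x))\big)_E .
\]
Then $h_N(0)=0$, $f_N(0)=F(\Sigma)$ and $\nabla f_N(0)=0$.

If $N'>N$, the equations for $h_N$ and $h_{N'}$ differ by multiples of the $a_E^N$. Treat these powers as independent parameters in the implicit function theorem. This shows that $a_N-a_{N'}$ and $f_N-f_{N'}$ lie in the $N$-th power of the ideal generated by $a_{N'}$. By Nakayama's lemma this ideal, $\mathcal I$, does not depend on $N'$. So the Taylor series converge to formal series $\hat f$ and $\hat a$ in $\RR[[x]]$, with
\begin{equation}\label{eq:ideal}
\hat f-f_N\in\mathcal I^N,\qquad\hat a-a_N\in\mathcal I^N,\qquad\nabla\hat f-\nabla f_N\in\mathcal I^{N-1}.
\end{equation}

\subsection{Cylindrical ends do not open}
A \emph{real formal arc} is an element $c(s)\in(s\RR[[s]])^d$. For $n=2$, the following is the central assertion of \cite{OAI}.

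\begin{theo}\label{thm:noopen}
If $c$ is a real formal arc with $\nabla\hat f(c)=0$, then $\hat a(c)=0$.
\end{theo}

\begin{proof}
Suppose not. Let $q$ be the order of $\hat a(c)$, and write $\hat a_E(c)=\alpha_Es^q+\cdots$. Let $\alpha$ be an $\alpha_E$ of largest modulus, and put $\zeta=-1/(\alpha s^q)$. Call $E$ \emph{active} if $\alpha_E=\alpha$. A function of $s$ is \emph{flat} if it is $O(|s|^j)$ for all $j$.

\emph{Step 1: replacing the arc.} This is a standard use of Tougeron's implicit function theorem \cite{To}. An \emph{expression} is a real polynomial in $x$ and the derivatives of $\hat f$. Among the expressions that vanish on $c$, choose as many as possible, $g_1,\dots,g_j$, whose differentials along $c$ are independent over $\RR((s))$. Split $x=(x',x'')$ so that $\Delta=\det(\partial g/\partial x')$ has finite order $m_0$ along $c$.

Substitute $x=c+(s^{m_0}y',s^{2m_0}y'')$. The formal implicit function theorem solves $g=0$ for $y'$ as a power series in $(s,y'')$. Consider the vector fields $\Delta\partial_{x''_i}+\cdots$ that annihilate $g$. Applied to an expression, each gives a minor of size $j+1$. By maximality, they preserve the set of expressions that vanish on $c$. So all $y''$-derivatives of such an expression, restricted to $\{g=0\}$, vanish at $y''=0$. It therefore vanishes identically on $\{g=0\}$.

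In particular $\nabla\hat f=0$ on $\{g=0\}$. We may thus replace $c''$ by a high truncation, without changing $q$, $m_0$ or the $\alpha_E$. From now on $c''$ is a polynomial, and $c'$ is determined by $g(c)=0$.

\emph{Step 2: realizations.} Fix $M>2q+m_0+1$. Let $\mathcal B_s\subset\CC^d$ be the ball of radius $|s|^M$ about the value at $s$ of the truncation of $c$ at order $M$. For $x\in\mathcal B_s$ we have $a_{N,E}(x)\,\zeta\to-\alpha_E/\alpha$ as $s\to0$.

A \emph{choice} $\bc$ assigns to each cylindrical end a real contour of length comparable to $|\zeta|$, or one of the two contours defining $S^\pm$. We require it to be controlled for these openings. On conical ends we use $[t_0,\infty)$.

By \eqref{eq:taylor}, $\cD^\bc-\cD^N=O(|s|^{qN})$ on a ball of radius $|s|^{q+1}$ about $h_N(x)$. So Lemma \ref{lem:match} gives a unique solution $h^\bc(x)$ of $\cD_0+\sum\cD^\bc=0$ in this ball, for large $N$. Put $f^\bc=S_0+\sum S^\bc$, evaluated there. It is holomorphic, and $f^\bc-f_N=O(|s|^{qN})$ on $\mathcal B_s$ for every $N$.

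To compare two choices, let $h_\mu$ solve the matching equation for $(1-\mu)\cD^\bc+\mu\cD^{\bc'}$. By \eqref{eq:var},
\begin{equation}\label{eq:compare}
f^{\bc'}-f^\bc=\int_0^1\sum_E(S_E^{\bc'}-S_E^\bc)(h_\mu)\,d\mu+O\big(|\zeta|^Ce^{-\min\Re t_1}\big).
\end{equation}

Replace $\hat f$ by $f^\bc$ in the expressions $g$, and solve $g(x',c''(s))=0$ by Newton's method, starting from a high truncation of $c'$. This gives a holomorphic arc $c^\bc(s)\in\mathcal B_s$ with asymptotic expansion $c$. For two choices,
\begin{equation}\label{eq:arcs}
|c^\bc-c^{\bc'}|\le|s|^{-C}\sup_{\mathcal B_s}|f^\bc-f^{\bc'}| .
\end{equation}
Since $\nabla\hat f(c)=0$, both $\nabla f^\bc(c^\bc)$ and
\[
V^\bc(s):=f^\bc(c^\bc(s))-F(\Sigma)
\]
are flat.

\emph{Step 3: real contours.} We use the Ramis--Sibuya argument (see \cite{MR}). Fix a small $\eps>0$. Let $V^T$ correspond to the choice $[t_0,T]$ on all cylindrical ends. It is holomorphic on the annulus $(1-2\eps)|\zeta|\le T\le(1-\eps)|\zeta|$. By \eqref{eq:TT}, \eqref{eq:compare} and \eqref{eq:arcs}, two such functions differ by $O(e^{-(1-3\eps)|\zeta|})$.

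Patch them with a radial partition of unity. We get a flat function $V$ on a disc, with $\bar\partial V=O(e^{-(1-4\eps)|\zeta|})$. The Cauchy--Pompeiu formula for $V/s^j$ gives
\[
|V(s)|\le|s|^j\Big(C^{j+1}+C\sup_{s'}|s'|^{-j}e^{-(1-4\eps)|\zeta(s')|}\Big).
\]
Take $j=\lfloor q(1-4\eps)|\zeta|\rfloor$. For small $s$ we conclude that
\begin{equation}\label{eq:gevrey}
|V^T(s)|\le e^{-(1-5\eps)|\zeta|}.
\end{equation}

\emph{Step 4: lateral contours.} Fix a branch $s(\zeta)$ near the positive axis, and consider the disc $|\zeta-\zeta_0|\le\vartheta\zeta_0$. Let $f^\pm$ and $V^\pm$ correspond to the choice of $S^\pm$ on the active ends, and of $[t_0,(1+2\vartheta)\zeta_0]$ on the other cylindrical ends. The latter contours are controlled if $\vartheta$ is small, since $\alpha_E/\alpha\in[-1,1)$ for them. On active ends $t_a=\zeta+o(\zeta_0)$.

By Proposition \ref{prop:jump}(2) and \eqref{eq:compare}--\eqref{eq:gevrey}, $|e^\zeta V^\pm|\le e^{C\eps\zeta_0}$ on the disc. On the part where $\pm\Im\zeta\ge\vartheta\zeta_0/2$ we have $|\zeta|-\Re\zeta\ge c\zeta_0$, so there $|e^\zeta V^\pm|\le e^{(C\eps-c)\zeta_0}$. Since $\eps$ is arbitrary, the two-constants theorem gives $c'>0$ with
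\begin{equation}\label{eq:upper}
|V^+|+|V^-|\le e^{-\Re\zeta-c'\zeta_0}\qquad\text{for }|\zeta-\zeta_0|\le\vartheta\zeta_0/2 .
\end{equation}

\emph{Step 5: the jumps do not cancel.} On an active end, throughout $\mathcal B_s$, we have $1/a_E=p_E(1/s)+o(1)$ for a real polynomial $p_E$. Put
\[
J_E=\zeta^{-c_E}e^{p_E(1/s)},\qquad\text{so that}\quad|J_E|=e^{-\Re\zeta+o(\zeta_0)} .
\]
By Proposition \ref{prop:jump}(1) and \eqref{eq:compare}, $f^+-f^-=\sum_E(|\SS^k|\mathfrak s_k+o(1))J_E$ on $\mathcal B_s$. By \eqref{eq:arcs} and the flatness of $\nabla f^-(c^-)$, the same formula holds for $V^+-V^-$.

Group the active ends according to $c_E$ and the non-constant part of $p_E$. Within a group, the ratios of the $J_E$ are positive constants. Along a generic ray in $\zeta$ close to the positive axis, the ratio between two different groups tends to $0$ or $\infty$. So one group dominates. As $\mathfrak s_k\neq0$, we get $|V^+-V^-|\ge e^{-\Re\zeta-o(\zeta_0)}$ on that ray, with $\zeta_0=|\zeta|$. This contradicts \eqref{eq:upper}.
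\end{proof}

\begin{coro}\label{cor:finite}
There is an integer $m\ge1$ such that, for every $N\ge2m+2$, we have $|a_N|^{2m+1}\le|\nabla f_N|$ near $0\in\RR^d$.
\end{coro}

\begin{proof}
By Theorem \ref{thm:noopen} and the real Nullstellensatz (Theorem \ref{thm:null}), there is $m$ such that each $\hat a_E^{2m}$, plus a sum of squares, lies in the ideal generated by $\nabla\hat f$. So $\ord\nabla\hat f(c)\le2m\ord\hat a(c)$ for every real arc $c$.

If the claim failed, the curve selection lemma would give an analytic arc with $\ord a_N(c)=q<\infty$ and $\ord\nabla f_N(c)\ge(2m+1)q$. By \eqref{eq:ideal}, the same would hold for $\hat a$ and $\hat f$, a contradiction.
\end{proof}

Fix $N=4m+3$. \L ojasiewicz's inequality \cite{Lo} gives $\theta\in(0,\frac12)$ such that, near $0$,
\begin{equation}\label{eq:loj}
|f_N-F(\Sigma)|\le C|\nabla f_N|^{1+2\theta}.
\end{equation}

\section{The localized \L ojasiewicz--Simon inequality}\label{sec:loj}

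A Radon measure $\mu$ is \emph{regular in $B_R$, with bounds $(C_j)$}, if in $B_R$ it is the area measure of a smooth properly embedded hypersurface $M$ with $|\nabla^j\mathrm{II}|\le C_j$ for all $j$.

\begin{theo}\label{thm:loj}
There is $C_\Sigma$, depending only on $\Sigma$, with the following property. Given $\lambda_0$ and $(C_j)$, there are $\eps,C,T_*>0$ such that the following holds for $T\ge T_*$. Suppose that $\mu$ has entropy at most $\lambda_0$ and is regular in $B_{2\sqrt T+2}$ with bounds $(C_j)$. Suppose also that in $B_{1/\eps}$ it is a graph over $\Sigma$ of $C^2$-norm at most $\eps$, and that
\[
\int_{M\cap B_{2\sqrt T+2}}|\phi|^2\rho\le e^{-(1+\theta)T}.
\]
Then:
\begin{enumerate}
\item $|F(\mu)-F(\Sigma)|\le Ce^{-(\frac12+\theta)T}$.
\item In $B_{2\sqrt T-1}$ we have $|\mathrm{II}|\le C_\Sigma$, and $M$ consists of a single graphical sheet in the ball of radius $1/C_\Sigma$ about each of its points.
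\item The trace $h$ of $M$ has $|a(h)|\le Ce^{-T/(4m+2)}$.
\end{enumerate}
\end{theo}

\begin{proof}
The derivatives of $\phi$ are $O(\sqrt T)$. Interpolating on unit balls, we get for each $j$ and large $T$
\begin{equation}\label{eq:phi}
|\nabla^j\phi|\le e^{|X|^2/8-T/2-\theta T/4}\qquad\text{in }B_{2\sqrt T+1}.
\end{equation}
In particular $|X^\perp|$ is bounded, so $|X|$ has no critical points on $M$ outside a fixed ball. Thus $M$ has no sheets other than those that continue the ends.

Let $v$ be the graph function of $M$ over the core, $h$ its trace, and $x=\pi v$. These are small when $\eps$ is small. On cylindrical ends we use the coordinates given by $a=a(h)$ and $\xi=\xi(h)$. Consider the statement
\begin{itemize}
\item[$(*_{T'})$] $|a|\le T'^{-2}$, and on each end $M$ is given on $[t_0,T']$ by a function $u$ with $|u-u_{4T'}|_t\le\exp(-T'^{1/5})$.
\end{itemize}
Fix a large $T_1$. If $\eps$ is small, $(*_{T'})$ holds for $T'\in[T_1,2T_1]$. This is because it holds, with room to spare, for $\Sigma$ itself, by Lemma \ref{lem:nonlin}(1).

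\emph{Extension.} Suppose that $(*_{T'})$ holds and that $T''=T'+2T'^{1/4}\le T$. The model $u_{4T'}$ describes a real shrinker of bounded curvature. So near $t=T'$ all derivatives of its curvature are bounded \cite{EH}. The height of $M$ over the model therefore has bounded derivatives there, at unit scale. By interpolation, these derivatives are smaller than any power of $1/T'$ for $t\le T'$.

The region $T'\le t\le T''$ has width $O(T'^{-1/4})$ in $\RR^{n+1}$, so Taylor's formula gives the same smallness on it. Passing to the norm $|\cdot|_t$ costs only a fixed power of $T'$. Hence $u$ extends to $[t_0,T'']$ with $|u-u_{4T'}|_t\le1/T'$. In particular, $u$ is small.

\emph{Improvement.} By \eqref{eq:phi}, $\|\cE(u)\|_\nu\le Ce^{(t-T'')/2}$. So Lemma \ref{lem:nonlin}(1) gives
\begin{equation}\label{eq:close}
|u-u_{4T'}|_t\le Ce^{(t-T'')/2}\qquad\text{on }[t_0,T''].
\end{equation}
On the core, $v$ solves the equation for $v(h,x)$ up to $O(e^{-T/2})$, so $v-v(h,x)=O(e^{-T/2})$. As $M$ is smooth, its momenta on the two sides of $\partial\Sigma_0$ cancel. With \eqref{eq:taylor} we obtain
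\[
\Big\|\cD_0(h,x)+\sum_E\cD^N_E(h)\Big\|_{\nu+1}\le C(e^{-T''/2}+|a|^N),\qquad|\partial_xS_0(h,x)|\le Ce^{-T/2}.
\]
Lemma \ref{lem:match} and \eqref{eq:dS} then give
\[
\|h-h_N(x)\|_{\nu+2}+|\nabla f_N(x)|\le C(e^{-T''/2}+|a|^{N-1}).
\]
By Corollary \ref{cor:finite}, $|a|^{2m+1}$ satisfies the same bound. As $N-1=4m+2$ and $a$ is small,
\begin{equation}\label{eq:a}
|a|^{2m+1}+\|h-h_N(x)\|_{\nu+2}+|\nabla f_N(x)|\le Ce^{-T''/2}.
\end{equation}
Now \eqref{eq:close}, \eqref{eq:a} and \eqref{eq:TT} imply $(*_{T'+T'^{1/4}})$.

\emph{Conclusion.} By induction we reach $T''=T$, and \eqref{eq:a} gives (3). Since $u$ is small on $[t_0,T]$, the ends of $M$ are close, at unit scale, to round cylinders or to planes. They are separated because the links are disjoint. This gives (2).

For (1), the entropy bound shows that the part of $\mu$ beyond $t=T$ contributes $O(T^Ce^{-T})$. On each end, expand the Gaussian area of $u$ about the model. The linear term is an exit term, and by \eqref{eq:close} the quadratic term is at most $\int t^Ce^{-t}e^{t-T}dt$. Both are $O(T^Ce^{-T})$. On the core, $F(v)=S_0(h,x)+O(e^{-T})$, because $\pi v=x$ and $v(h,x)$ is critical. Using \eqref{eq:taylor}, and then \eqref{eq:dS} and \eqref{eq:a},
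\[
F(\mu)=S_0(h,x)+\sum_ES_E^N(h)+O(T^Ce^{-T})=f_N(x)+O(T^Ce^{-T}).
\]
Now (1) follows from \eqref{eq:loj} and \eqref{eq:a}.
\end{proof}

\section{The uniqueness of tangent flows: proof of Theorem \ref{thm:main}}\label{sec:unique}

Let $\mu_\tau$ be the rescaled flow, and let $\lambda_0$ bound its entropy. Then $E(\tau)=F(\mu_\tau)-F(\Sigma)$ decreases to $0$. Define
\[
d(\mu,\mu')=\sup\Big\{\Big|\int\chi\rho\,d(\mu-\mu')\Big|:0\le\chi\le1,\ |\nabla\chi|\le1\Big\}.
\]
Apply Brakke's inequality \eqref{eq:brakke} to $\chi$ and to $1-\chi$. This gives
\begin{equation}\label{eq:d}
d(\mu_\tau,\mu_{\tau'})\le C\,(E(\tau)-E(\tau'))^{1/2}\qquad\text{for }0\le\tau'-\tau\le1 .
\end{equation}
By compactness and Brakke's regularity theorem \cite{Br}, $\mu_\tau$ is smoothly close to $\Sigma$ on any given ball, provided that $d(\mu_{\tau'},\Sigma)$ is sufficiently small for $|\tau'-\tau|\le1$.

The next lemma is the only information about the far part of the flow that we need. It allows the flow to be singular, or to lose mass, outside the ball considered.

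\begin{lemm}\label{lem:prop}
There are $\sigma\in(0,\frac12)$ and $(C_j)$, depending only on $C_\Sigma$, $\lambda_0$ and $n$, with the following property. If $\mu_\tau$ satisfies conclusion (2) of Theorem \ref{thm:loj} in $B_R$, then for almost every $\tau'\in[\tau+\frac\sigma2,\tau+2\sigma]$, $\mu_{\tau'}$ is regular in $B_{e^{\sigma/4}(R-1)}$ with bounds $(C_j)$.
\end{lemm}

\begin{proof}
View $\mu_\tau$ as the time $-1$ slice of an unrescaled flow. Take $\sigma$ small. Then the Gaussian ratios computed on this slice, with centers in $B_{R-1/2}\times(-1,-e^{-3\sigma}]$, are as close to being at most $1$ as we like. By monotonicity the same holds at all smaller scales. So Theorem \ref{thm:reg} applies at every point of the support, at a scale comparable to $\sqrt\sigma$. At a time where $F(\mu_{\tau'})$ is continuous, $\mu_{\tau'}$ is the limit of the earlier measures by \eqref{eq:d}, and so it is regular. Rescaling gives the claim.
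\end{proof}

Enlarge the $C_j$ to exceed those of $\Sigma$, and take $\eps$ and $T_*$ from Theorem \ref{thm:loj}. Fix a small $\eps_1>0$. Then choose $\tau_0$ large, along the sequence that converges to $\Sigma$. Put $\tau_j=\tau_0+j\sigma$ and $E_j=E(\tau_j)$, and define $\delta_j$ and $T_j$ by
\[
\delta_{-1}^2=\eps_1,\qquad\delta_j^2=\tfrac12\delta_{j-1}^2+\tfrac4\sigma(E_j-E_{j+1}),\qquad e^{-(1+\theta)T_j}=\delta_j^2 .
\]
All $T_j$ are as large as we like, and $T_{j+1}\le T_j+1$. By \eqref{eq:brakke}, the times $s_j\in(\tau_j,\tau_j+\frac\sigma2)$ at which $\int|\phi|^2\rho\,d\mu_{s_j}\le\delta_j^2$ form a set of positive measure. We choose $s_j$ inductively from this set, avoiding the exceptional times of Lemma \ref{lem:prop}.

We claim that Theorem \ref{thm:loj} applies to $\mu_{s_j}$ with $T=T_j$, for every $j$. For $j=0$ this holds if $\tau_0$ is large, since $T_0$ is bounded in terms of $\eps_1$. Suppose that it holds for $j\le J$. Put $\theta'=\theta/(1+\theta)$ and
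\[
\tilde E_j=\delta_j^2+\tfrac4\sigma E_{j+1}.
\]
Conclusion (1) gives $E_{j+1}\le E(s_j)\le C\delta_j^{1+\theta'}$. Hence
\begin{equation}\label{eq:disc}
\tilde E_j\le C\delta_j^{1+\theta'},\qquad\tilde E_j-\tilde E_{j+1}=\tfrac12\delta_j^2 .
\end{equation}
With $\beta=\theta'/(1+\theta')$, concavity gives $\tilde E_j^\beta-\tilde E_{j+1}^\beta\ge c\,\delta_j$. So
\begin{equation}\label{eq:sum}
\sum_{j=i}^J\delta_j\le C\tilde E_i^\beta .
\end{equation}
By \eqref{eq:d}, $d(\mu_\tau,\Sigma)$ stays small up to time $\tau_J+2$, if $\eps_1$ is small and $\tau_0$ is large. So $\mu_{s_{J+1}}$ is $\eps$-close to $\Sigma$ in $B_{1/\eps}$. By conclusion (2) and Lemma \ref{lem:prop}, it is regular in the ball of radius
\[
e^{\sigma/4}(2\sqrt{T_J}-2)\ge2\sqrt{T_{J+1}}+2 .
\]
This proves the claim.

Thus $\sum\delta_j<\infty$, and by \eqref{eq:d} the measures $\mu_\tau$ converge as $\tau\to\infty$. The limit is $\Sigma$, since it is $\Sigma$ along a subsequence. This proves Theorem \ref{thm:main}. \qed

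\subsection{Rate of convergence}\label{sec:rate}
By \eqref{eq:disc}, $\tilde E_j-\tilde E_{j+1}\ge c\tilde E_j^{2/(1+\theta')}$. So $\tilde E_j\le Cj^{-(1+\theta')/(1-\theta')}$. As $\theta'/(1-\theta')=\theta$, \eqref{eq:sum} gives
\[
d(\mu_\tau,\Sigma)\le C\tau^{-\theta}.
\]
On a fixed ball, $\mu_\tau$ is the graph of a function $u$ with bounded derivatives. Testing with a cut-off of the squared distance to $\Sigma$ gives $\int u^2\le C\tau^{-\theta}$. By interpolation, $u=O(\tau^{-\theta/3})$ in every $C^j$ on compact sets.

\subsection{Proof of Corollary \ref{cor:R3}}
The flow has compact support, and hence bounded entropy at times just before the given one. By Theorem \ref{thm:BK}, one tangent flow has multiplicity one and a shrinker as in Definition \ref{def:ends}. Theorem \ref{thm:main} applies. The flows named in the corollary are almost regular by \cite[Theorem 1.1]{BK}. \qed

\subsection{Proof of Corollary \ref{cor:rigid}}
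For large $i$, run the induction above for the static rescaled flow $\Sigma_i$. Now $\delta_j^2=2^{-j-1}\eps_1$, and closeness to $\Sigma$ in $B_{1/\eps}$ holds by assumption. So Theorem \ref{thm:loj} applies with $T_j\to\infty$. It gives $F(\Sigma_i)=F(\Sigma)$ and $a(h)=0$. Its proof shows that each end of $\Sigma_i$ is given by a small solution on $[t_0,\infty)$, so $\Sigma_i$ is diffeomorphic to $\Sigma$. On a cylindrical end this solution has the same trace as $u_0$. It therefore equals $u_0$ by Lemma \ref{lem:nonlin}(1), and it decays. \qed

\appendix
\section{Standard definitions and quoted results}\label{app}

The entropy of a measure is the supremum of $F$ over its translates and dilates. The rescaled flow $\mu_\tau$ is the time $-e^{-\tau}$ slice of $\cM$, dilated by $e^{\tau/2}$. For bounded Lipschitz $\chi\ge0$, Brakke's inequality and the entropy bound give
\begin{equation}\label{eq:brakke}
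\int\chi\rho\,d\mu_\tau\Big|_{\tau_1}^{\tau_2}\le\int_{\tau_1}^{\tau_2}\!\!\int\big(|\nabla\chi||\phi|-\chi|\phi|^2\big)\rho\,d\mu_\tau\,d\tau .
\end{equation}
Here $|\nabla\chi|$ denotes the local Lipschitz constant.

\begin{theo}[\cite{Br,Wh,ST}]\label{thm:reg}
Given $n$ and $\lambda_0$, there are $\eps,c>0$ with the following property. Consider an integral Brakke flow of entropy at most $\lambda_0$. Suppose that its Gaussian ratios, at scales up to $r$, are at most $1+\eps$ in the backward parabolic ball of radius $r$ about a point of its support. Then in the backward ball of radius $cr$, before the final time, it is a smooth graphical flow of multiplicity one with $|\nabla^j\mathrm{II}|\le C_jr^{-1-j}$.
\end{theo}

\begin{theo}[{\cite[Theorems 1.2 and 1.10, Lemma 2.13]{BK}}]\label{thm:BK}
Every backward tangent flow of a bounded almost regular flow in $\RR^3$ is the multiplicity one flow of a smooth properly embedded shrinker. This shrinker has finitely many ends, with pairwise disjoint links, and each end is conical or cylindrical.
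\end{theo}

\begin{theo}[Real Nullstellensatz; see \cite{Ru,AS}]\label{thm:null}
Let $\mathcal J\subset\RR[[x]]$ be a proper ideal. If $g$ vanishes on every real formal arc on which $\mathcal J$ vanishes, then $g^{2m}+\sum g_i^2\in\mathcal J$ for some $m\ge1$ and finitely many $g_i\in\RR[[x]]$.
\end{theo}

\end{document}
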